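\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Pb{\mathbb{P}}\def\Eb{\mathbb{E}}\def\Qb{\mathbb{Q}}\def\Rb{\mathbb{R}}\def\Zb{\mathbb{Z}}\def\Bb{\mathbb{B}}
\def\Ic{\mathcal{I}}\def\Hc{\mathcal{H}}\def\Gc{\mathcal{G}}\def\Kc{\mathcal{K}}\def\Tc{\mathcal{T}}\def\Sc{\mathcal{S}}
\def\Ac{\mathcal{A}}\def\Dc{\mathcal{D}}\def\BK{\mathcal{BK}}\def\Pp{\mathbf{P}_p}\def\ind{\mathbf{1}}
\def\hg{\operatorname{ht}}\def\diam{\operatorname{diam}}\def\eps{\varepsilon}

\begin{document}
\title{Biased random walk on supercritical percolation: Quenched stable fluctuations in the ballistic regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider biased random walk on the infinite cluster of supercritical percolation on $\Zb^d$, with trapping exponent $\gamma\in(1,2)$. Bowditch and Croydon proved that, under the annealed law, its fluctuations have order $n^{1/\gamma+o(1)}$. We show that for $d\geq3$ and almost every fixed environment, the fluctuations divided by $n^{1/\gamma}$ converge to a stable L\'evy process if the bias direction is irrational, and to a semi-stable one along geometric subsequences otherwise. We also obtain sharp almost-sure envelopes. For every $d\geq2$, we prove that the quenched law concentrates about the annealed law, with variance at most $n^{-1/2+o(1)}$ for $d=2$ and $n^{-1+o(1)}$ for $d\geq3$. The last exponent is optimal.
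\end{abstract}

\section{Introduction}

A bias drives a random walk through a disordered medium, but also holds it in the dead ends of that medium. On the supercritical percolation cluster, the speed is positive for weak biases and zero for strong ones \cite{BGP,S}, and Fribergh and Hammond \cite{FH} located the transition. In the upper part of the ballistic phase the fluctuations are larger than diffusive. Their exponent was found by Bowditch and Croydon \cite{BC}. By analogy with trees \cite{BFGH,H}, they are expected to be stable, up to a lattice effect in rational directions; see \cite[Conjecture 4.2]{BF} and \cite[Section 1]{BC}.

The distributional results of \cite{BC,FH} are averaged over the environment. Here we ask what happens in one fixed environment. The answer can be quite different: on $\Zb$, the annealed stable law of \cite{KKS} has no quenched counterpart \cite{P}. Quenched limits are known for sub-ballistic walks among positive heavy-tailed conductances \cite{DS,FLS}. In that model the tail of the traps comes from an assumption on single edges, whereas for percolation it has to be derived.

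We turn to the model. Let $P_p$ be bond percolation on $\Zb^d$ with $d\geq2$ and $p\in(p_c(d),1)$. Let $\Ic$ be the event that $0$ lies in the infinite cluster $\mathcal C_\infty$, and put $\Pp=P_p(\cdot\,|\,\Ic)$. Fix $\lambda>0$ and a unit vector $\vec\ell$, and call $h(x)=x\cdot\vec\ell$ the height of $x$. In the configuration $\omega$, an open edge $\{x,y\}$ has conductance $c(x,y)=e^{\lambda(h(x)+h(y))}$. We write $P_x^\omega$ for the (quenched) law of the associated walk $X$ started from $x$, and $\Pb_p=\int P_0^\omega\,\Pp(d\omega)$ for the annealed law. Set $\Delta_s=\inf\{k:h(X_k)\geq s\}$. The direction $\vec\ell$ is \emph{rational} if $h(\Zb^d)=\varrho\Zb$ for some $\varrho>0$, and \emph{irrational} otherwise.

For $x\in\mathcal C_\infty$, let $\BK(x)$ be the minimum of $\sup_i(h(x)-h(x_i))$ over infinite open self-avoiding paths $(x_i)$ from $x$. Put $\BK=0$ off $\mathcal C_\infty$. By \cite[Proposition 1.1]{FH}, there is $\zeta\in(0,\infty)$ with
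\begin{equation}\label{bk}
\Pp(\BK(0)>H)=e^{-\zeta H+o(H)}.
\end{equation}
The trapping exponent is $\gamma=\zeta/2\lambda$. When $\gamma>1$, $X_n/n\to\vec v$ almost surely, and $v=h(\vec v)>0$ \cite{FH}. When $\gamma\in(1,2)$, \cite[Theorem 1.1]{BC} states that
\begin{equation}\label{bc}
\frac{\log|h(X_n)-nv|}{\log n}\to\frac1\gamma\quad\text{in $\Pb_p$-probability},
\end{equation}
that almost surely the upper limit is $1/\gamma$ and the lower limit (with $\log_+$) is $0$, and that the same is true of $\Delta_s-s/v$. Our first result replaces these limits in probability by a quenched functional limit theorem.

\begin{thm}\label{main}
Let $d\geq3$ and $\gamma\in(1,2)$. There is a centred L\'evy process $\Sc$, with no Gaussian part and no negative jumps, whose L\'evy measure gives mass $\psi(x)x^{-\gamma}$ to $(x,\infty)$ for a function $\psi$ bounded away from $0$ and $\infty$, such that the following holds for $\Pp$-a.e.\ $\omega$.

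(a) If $\vec\ell$ is irrational, then $\psi$ is constant, so that $\Sc$ is $\gamma$-stable. Under $P_0^\omega$,
\begin{equation}\label{lim}
\left(\frac{X_{\lfloor nt\rfloor}-nt\vec v}{n^{1/\gamma}}\right)_{t\geq0}\to(-\Sc_t\vec v)_{t\geq0},\qquad
\left(\frac{\Delta_{\lfloor nt\rfloor}-nt/v}{n^{1/\gamma}}\right)_{t\geq0}\to(\Sc_{t/v})_{t\geq0}
\end{equation}
in distribution for the Skorokhod $M_1$ topology.

(b) If $\vec\ell$ is rational, then $\psi(e^{2\lambda\varrho}x)=\psi(x)$. Along any sequence for which $\log n\to\log b$ modulo $\zeta\varrho$, \eqref{lim} holds under $P_0^\omega$ with $\Sc_t$ replaced by $b^{-1/\gamma}\Sc_{bt}$.
\end{thm}

The second result measures how little the environment matters, and includes the plane. Say that a function $F$ of a path $(x_0,\dots,x_n)$ is \emph{$n$-admissible} if
\[|F|\leq1\qquad\text{and}\qquad|F(x)-F(x')|\leq n^{-1/\gamma}\max_{k\leq n}|x_k-x'_k|.\]
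Put $\beta=1/2$ if $d=2$, and $\beta=1$ if $d\geq3$.

\begin{thm}\label{conc}
Let $d\geq2$ and $\gamma\in(1,2)$. For any deterministic sequence of $n$-admissible functions $F_n$,
\[\operatorname{Var}_{\Pp}(E_0^\omega F_n)\leq n^{-\beta+o(1)},\qquad |E_0^\omega F_n-\Eb_pF_n|\leq n^{-\beta/2+o(1)}\quad\Pp\text{-a.s.}\]
If $d\geq3$, the variance equals $n^{-1+o(1)}$ for $F_n=\min\{1,n^{-1/\gamma}(nv-h(X_n))_+\}$.
\end{thm}

Taking $F_n=\min\{n^{-\eps},n^{-1/\gamma}|h(X_n)-nv|\}$ with $\eps$ small shows that, also for $d=2$, \eqref{bc} holds in $P_0^\omega$-probability for almost every $\omega$. The third result sharpens the almost-sure upper limit of \cite{BC}, and shows that the walk can fall much further behind than it can get ahead.

\begin{thm}\label{as}
Let $d\geq3$ and $\gamma\in(1,2)$.

(a) For non-decreasing $\varphi\geq1$, $\limsup_n|h(X_n)-nv|/(n\varphi(n))^{1/\gamma}$ is $\Pb_p$-a.s.\ equal to $0$ or $\infty$, according as $\sum_n1/(n\varphi(n))$ converges or diverges.

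(b) If $\vec\ell$ is irrational, then, $\Pb_p$-a.s.,
\[\limsup_{n\to\infty}\frac{h(X_n)-nv}{n^{1/\gamma}(\log\log n)^{1-1/\gamma}}=\frac{v\gamma}{\gamma-1}\big(\psi\,\Gamma(2-\gamma)\big)^{1/\gamma}.\]
\end{thm}

We do not identify a limit law for $d=2$, although by Theorem \ref{conc} an annealed one at scale $n^{1/\gamma+o(1)}$ is automatically quenched. Nor do we decide whether $\psi$ is non-constant in rational directions.

For Theorem \ref{conc}, we reveal the edges in order of height and bound the martingale increments by the number of meetings of two walks in one environment. This strategy is due to Berger and Zeitouni \cite{BZ}; see also \cite{BS,RS}. Our bounds on the increments are predictable and do not depend on $F_n$, which gives an almost-sure rate along all $n$.

For Theorems \ref{main} and \ref{as} we also need the exact tail of a regeneration time. Deep traps for $d\geq3$ are chains of small pieces, and inserting a piece multiplies the holding time by an explicit factor. This yields an approximate renewal equation, which we solve as in Goldie's implicit renewal theory \cite{Go}. The chain structure of long finite clusters goes back to \cite{FH}, and Fribergh and Hammond have since proved a mass gap for it \cite{FH2,FH3}; see also \cite{AK}. We need a version for slabs, and prove it directly, using a surface bound in the style of \cite{KZ,FH} and a coarse-graining in the style of \cite{AK,CI}.

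Section \ref{perc} contains the percolation estimates, and Section \ref{walk} treats the walk. Constants $c,C\in(0,\infty)$ may vary between lines. We order and orient the axes so that $a:=h(e_1)\geq\dots\geq h(e_d)\geq0$. An edge then changes the height by at most $a\leq1$.

\section{Finite clusters in slabs}\label{perc}

In this section $d\geq3$. We state the two results needed later, and then prove them.

A \emph{slab} is a set $S=S[u,u')=\{x\in\Zb^d:u\leq h(x)<u'\}$ with $u,u'\in\Zb\cup\{\pm\infty\}$. Its thickness is $u'-u$, and a \emph{layer} is a slab of thickness one. Let $K_S(x)$ be the cluster of $x$ in the restriction of $\omega$ to $S$, viewed as a graph, and put $\hg A=\max_Ah-\min_Ah$. A \emph{tube} of $S$ is a finite cluster of $S$ that meets both extreme layers. An edge $\{z,z+e_1\}$ of a graph $A$ is a \emph{neck} if its endpoints are the only vertices of $A$ with height in $[h(z),h(z)+a]$. It is then the only lattice edge between the parts of $A$ below and above it.

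\begin{prop}\label{tubes}
There are $N$ and $\kappa>0$ such that, uniformly over slabs $S$ of thickness at least $N$ and $x,y\in S$:

(a) $P_p(H\leq\diam K_S(x)<\infty)\leq Ce^{-cH}$;

(b) $P_p(K_S(x)\text{ is finite},\ \hg K_S(x)\geq H)\leq e^{-\zeta H+o(H)}$;

(c) if $S$ has thickness $H$, then the probability that $K_S(x)$ is a tube with no neck in the middle third of $S$, or that $K_S(x)$ and $K_S(y)$ are distinct tubes, is at most $Ce^{-(\zeta+\kappa)H}$.
\end{prop}

A \emph{shape} is a finite connected subgraph $T$ of $\Zb^d$ whose unique lowest vertex is $0$. Let $\partial T$ consist of the lattice edges that touch $T$ but are not in $T$, and set
\[w(T)=p^{|E(T)|+1}(1-p)^{|\partial T|-2}.\]
We say that $y+T$ \emph{hangs} if its edges and $\{y-e_1,y\}$ are open and the rest of $y+\partial T$ is closed. This has probability $(1-p)w(T)$.

A \emph{link} is a shape $\sigma$ with a unique highest vertex $z$, and we put $h_\sigma=h(z)+a$. The shape $\sigma\oplus T$ is obtained by joining $\sigma$ to $z+e_1+T$ with the edge $\{z,z+e_1\}$, which is a neck. Counting edges gives $w(\sigma\oplus T)=w(\sigma)w(T)$. Every shape with a neck is uniquely of the form $\sigma\oplus T$ with $\sigma$ a neckless link. Define $\nu=\sum_\sigma w(\sigma)\delta_{h_\sigma}$, summing over neckless links.

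\begin{prop}\label{shapes}
We have $\sum_{\hg T\geq H}w(T)=e^{-\zeta H+o(H)}$. For every $q$, the sum $\sum_Tw(T)|T|^qe^{z\hg T}$ is finite for $z<\zeta$, and its restriction to neckless shapes is finite for $z<\zeta+\kappa$. Moreover, $e^{\zeta u}\nu(du)$ is a probability measure whose support generates the group $h(\Zb^d)$.
\end{prop}

We use two standard consequences of the Grimmett--Marstrand theorem \cite[Sections 7.2 and 7.4]{Gr}. Write $\Lambda_j(y)=y+[-j,j]^d$.
\begin{itemize}
\item[(P1)] With probability at least $1-Ce^{-cj}$, $\Lambda_j(y)$ contains an open path of diameter at least $j$, and any two open paths in $\Lambda_{3j}(y)$ of diameter at least $j$ are joined in $\Lambda_{3j}(y)$.
\item[(P2)] With positive probability, $0$ is joined to infinity within $[0,\infty)^d$.
\end{itemize}
We also use finite energy: if each configuration of $E$ can be moved into $E'$ by changing at most $k$ edges from a fixed set of $n$, then $P_p(E)\leq(Cn)^kP_p(E')$.

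\begin{lem}\label{slim}
There is $N$ such that Proposition \ref{tubes}(a) holds, as does the following for slabs of thickness at least $N$. For each $\delta>0$ there is $Q$ such that, for large $H$ and outside an event of probability $e^{-2\zeta H}$, if $A=K_S(x)$ is finite then it is \emph{slim}. This means that $\diam A\leq QH$, and that there is a lattice-connected set $V\ni x$ with $|V|\leq QH$ for which all but at most $\delta H$ layers are \emph{thin}: they contain at most $Q$ vertices of $A$, all in $V$.
\end{lem}

\begin{proof}
Using an orthonormal basis with first vector $\vec\ell$, cut $S$ into cells whose first side lies in $[N,2N]$ and whose other sides are $N$. The cells are indexed by $I\times\Zb^{d-1}$ for an interval $I$. Two are neighbours if their indices differ by at most one in each coordinate. A cell is \emph{good} if every open path in $S$ that starts in it and has diameter at least $N$ is joined to each neighbouring cell, in $S$ and within distance $C_0N$. We claim that, for a suitable $C_0$, this has probability tending to one as $N\to\infty$, uniformly in $S$.

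Let $j=\lfloor N^{1/3}\rfloor$, and call $y$ \emph{inner} if $\Lambda_{3j}(y)\subset S$. Apply (P1) at all inner vertices within distance $O(N)$ of the cell. With high probability, all open paths of diameter at least $j$ from these vertices are joined together and to each neighbouring cell.

It remains to treat a path that stays within $Cj$ of one face of $S$, by symmetry the lower one. It has extent at least $cN$ in some coordinate $i\geq2$. Let $z$ be a vertex of the path with least $i$th coordinate, and put $k=\lfloor\sqrt N\rfloor$. For $l=1,2,\dots$, explore the cluster of $z$ in $S\cap\Lambda_{2N}(z)$, using only edges with an endpoint whose $i$th coordinate is less than $z_i+lk$. Suppose that no inner vertex has been found and that a vertex $y$ with $y_i=z_i+lk$ is reached. Then $y+[0,k-1]^d$ is an unexplored subset of $S$. By (P2) and symmetry of the coordinates, with probability at least $c$ it contains an open path from $y$ to a vertex with first coordinate $y_1+k-1$, and such a vertex is inner. All $c\sqrt N$ trials fail with probability at most $e^{-c\sqrt N}$. A union bound over $z$ proves the claim.

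Now suppose that $A$ is finite with $\diam A\geq2N$, smaller clusters being trivially slim. Let $\mathbf A$ be the set of cells that meet $A$, together with the finite components of its complement. Both $\mathbf A$ and its complement are connected, and triangles generate the cycle space of the graph of cells. By \cite[Lemma 1]{T}, for every partition of a minimal cutset into two parts, some generating cycle meets both. Hence the set $\Gamma$ of cells of $\mathbf A$ with a neighbour outside $\mathbf A$ is connected. Each cell of $\Gamma$ meets $A$ and so is not good. A line in the second direction through any cell of $\mathbf A$ meets $\Gamma$ on both sides, so $\diam A\leq C|\Gamma|$. Goodness has finite range of dependence. For $N$ large, a Peierls bound therefore gives $P_p(|\Gamma|\geq g)\leq Ce^{-g}$. This proves (a), and allows us to assume that $|\Gamma|\leq Q_0H$.

Let $g_i$ be the number of cells of $\Gamma$ with first index $i$. A cell of $\mathbf A$ in this row is determined by the last cells of $\mathbf A$ on the lines through it in the second and third directions. (Here we use $d\geq3$.) So the row has at most $g_i^2$ cells of $\mathbf A$, each connected to $\Gamma$ through such cells. Put $K=2NQ_0/\delta$. The rows with $g_i>K$ cover at most $\delta H$ layers. Adding to $\Gamma$ the cells of $\mathbf A$ in all other rows gives a connected set of at most $(1+K)|\Gamma|$ cells. Thicken this set and add a path to $x$ to obtain $V$.
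\end{proof}

\begin{proof}[Proof of Proposition \ref{tubes}(b)]
Let $g(H)=\sum_{\hg T\geq H}w(T)$. By (a), shapes of diameter more than $H^2$ have total weight at most $Ce^{-cH^2}$. Suppose that $T$ hangs and that $-e_1$ is joined to infinity below height $0$. By (P2) the latter is an independent event of positive probability. A highest vertex of $T$ then has $\BK>\hg T$. These events are disjoint for different $T$, so \eqref{bk} and a union bound give $g(H)\leq e^{-\zeta H+o(H)}$.

Next let $A=K_S(x)$ be slim with $\hg A\geq H$. There is a slab $S'$ of thickness at least $(1-2\delta)H-C$ whose extreme layers are thin and both met by one component of $A\cap S'$. Close the at most $4dQ$ edges by which this component can leave $S'$. At one of its lowest vertices $z$, open $\{z-e_1,z\}$ and close the other edges at $z-e_1$. The result is a cluster that is a translate of a shape. By finite energy, the probability in (b) is at most
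\[H^Cg((1-2\delta)H-C)+e^{-2\zeta H}.\]
As $\delta$ is arbitrary, (b) follows. If $\BK(0)>H+3$, then $K_{S[-\lfloor H\rfloor-2,\infty)}(0)$ is finite with height at least $H$. So the same bound and \eqref{bk} also give $g(H)\geq e^{-\zeta H+o(H)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tubes}(c)]
Polynomial factors in $H$ are harmless. By (a), we may thus assume that $x$ lies in the lowest layer. Fix $\delta=1/200$, and suppose that $A=K_S(x)$ is a slim tube.

\emph{Step 1: many narrow places.} Let $L$ be a large constant. Divide $S$, apart from two end pieces, into slabs $S_i$ of thickness $L$. Call $S_i$ \emph{usable} if both its extreme layers are thin. By averaging over the $L$ possible offsets, we can arrange that at most $2\delta H/L$ are not usable. If $S_i$ is usable, then $A\cap S_i$ is a union of at most $2Q$ clusters of $S_i$, each meeting an extreme layer. Call the lattice-connected components of $A\cap S_i$ \emph{strands}. Some strand has height at least $L-2$; choose one as the main strand. Say that $S_i$ is \emph{costly} if the main strand has diameter more than $D$, or another strand has height at least $L/4$.

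For finite lattice-connected $W\subset S_i$, let $\phi(W)$ be the probability that $W$ is a union of at most $2Q$ clusters of $S_i$. Opening fewer than $2Q$ edges makes $W$ a single cluster. By finite energy, (a), (b) and H\"older's inequality,
\[\sum_{W\ni z,\ \hg W\geq s}\phi(W)\leq C_1e^{-(1-\delta)\zeta s},\qquad\sum_{W\ni z,\ \diam W>D}\phi(W)\leq e^{-2\zeta L},\]
where $C_1$ does not depend on $L$, and $D=D(L)$ is large. For distinct strands, the events defining $\phi$ involve disjoint sets of edges.

Record the offset and which slabs are usable or costly, and why. For each usable slab, record also a vertex, lying in a thin layer, of the main strand and of the second strand where relevant. These at most $2H/L$ vertices belong to $V$. Listed along a depth-first tour of $V$ from $x$, they form a sequence whose increments have total length at most $2QH$. The number of such sequences with $k$ terms is at most $e^{2QH/L}(\sum_ze^{-|z|/L})^k$. So there are at most $(CL)^{CH/L}$ records, with $C$ independent of $L$. The probability that at least $H/(10L)$ slabs are costly is therefore at most
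\[(CL)^{CH/L}\exp\big(-(1-\delta)(1-2\delta+\tfrac1{40})\zeta H+O(L)\big).\]
For $L$ and then $H$ large, this is at most $e^{-1.005\zeta H}$.

Otherwise, the middle third of $S$ contains $n=\lceil H/(5L)\rceil$ usable slabs that are not costly. Only the main strand reaches the centre of such a slab. We obtain $z_1,\dots,z_n\in A$, with well separated heights, for which $A\cap\{|h-h(z_i)|\leq3\}$ has diameter at most $D$.

\emph{Step 2: creating necks.} Let $\mathcal F$ be the set of possible tubes that have such points but no neck in the middle third, and fix a choice of points for each. Given $A\in\mathcal F$ and $z=z_i$, delete the vertices with height in $[h(z),h(z)+a]$. Then add the path from $z-e_1$ to $z+2e_1$, and the full lattice subgraphs on the two sets
\[\{y:\max_{l\geq2}|(y-z)\cdot e_l|\leq D,\ h(y-z)\in J\},\qquad J=[-2a,0),\quad J=(a,3a].\]
Each set is connected, since it has two adjacent vertices in each $e_1$-column and neighbouring columns are joined. Together they contain all remaining vertices of $A$ that were adjacent to deleted ones. So the new graph is a possible tube with a neck at $z$, and its probability has changed by a bounded factor.

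Do this at $k$ of the $n$ points. The resulting tube has at most $7k$ necks in the middle third, including the $k$ new ones. It therefore arises from at most $C^k$ choices of $A$ and of the points. Hence
\[\binom nkP_p(K_S(x)\in\mathcal F)\leq C_2^k\,P_p(K_S(x)\text{ is a tube}).\]
Taking $k=\lfloor n/(eC_2)\rfloor$ and using (b) bounds $P_p(K_S(x)\in\mathcal F)$ by $e^{-\zeta H-k+o(H)}$, as required.

\emph{Step 3: two tubes.} Two tubes joined by no lattice edge depend on disjoint sets of edges, and so cost $e^{-2\zeta H+o(H)}$. If a lattice edge joins them, then opening it gives a tube with no neck in the middle third. By (a) and finite energy, this case follows from Steps 1 and 2.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shapes}]
The first claim was shown with part (b). If the cluster of $0$ is a neckless shape $T$, then it is a neckless tube of $S[0,\lfloor\hg T\rfloor+1)$. So the moment bounds follow from Proposition \ref{tubes} and H\"older's inequality. Put $\hat\nu(z)=\int e^{zu}\nu(du)$. Cutting at necks gives
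\[\sum_Tw(T)e^{z\hg T}=\sum_{k\geq0}\hat\nu(z)^k\sum_{T\text{ neckless}}w(T)e^{z\hg T}.\]
The left side is finite for $z<\zeta$ and infinite for $z>\zeta$. Near $\zeta$, the last sum is finite and $\hat\nu$ is continuous. Thus $\hat\nu(\zeta)=1$. Finally, every link is a concatenation of neckless ones. The single vertex has $h_\sigma=a$, and the path $0,e_1,e_1+e_i,2e_1+e_i$ has $h_\sigma=3a+h(e_i)$.
\end{proof}

\section{The biased random walk}\label{walk}

Section \ref{reg} sets up regeneration times, and Section \ref{tailsec} finds their tail. Section \ref{two} concerns two walks in one environment, and Section \ref{proofs} proves the main theorems. Sections \ref{reg} and \ref{two}, and the upper bounds of Theorem \ref{conc}, do not use Section \ref{perc} and apply for all $d\geq2$.

Write $\Pb$ for the annealed law without conditioning on $\Ic$. An event is \emph{negligible} if its probability decays faster than every power of the large parameter ($n$, $t$ or $e^H$). Besides \eqref{bk}, we import three facts.
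\begin{itemize}
\item $\Pb_p$-a.s., $h(X_k)\to\infty$ \cite{S}.
\item The diameter of a finite cluster has an exponential tail \cite[Section 8.4]{Gr}.
\item Complete $\vec\ell$ to an orthonormal basis $\vec\ell,f_2,\dots,f_d$. Let $\Bb(L)$ be the set of vertices with $|h(x)|<L$ and $|x\cdot f_i|<L^{d+4}$ for $i\geq2$. By \cite[Section 1.5]{FH},
\begin{equation}\label{exit}
\Pb_p(X\text{ leaves }\Bb(L)\text{ at a height less than }L)\leq Ce^{-cL}.
\end{equation}
\end{itemize}

\subsection{Regeneration times}\label{reg}

\begin{lem}\label{green}
Let $\Lambda$ be finite, $U\subset\Lambda$, $x\in\Lambda$ and $z\in\Lambda\cap\mathcal C_\infty$. Kill the walk when it leaves $\Lambda$.

(a) For $k\geq1$, the time spent in $U$ exceeds $Ck|\Lambda|^2e^{2\lambda\max_U\BK}$ with $P_z^\omega$-probability at most $e^{-k}$.

(b) The walk hits $x$ with $P_z^\omega$-probability at most $C|\Lambda|e^{-2\lambda(h(z)-h(x)-\BK(z))}$.
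\end{lem}

\begin{proof}
Let $\pi$ be the reversible measure and $G_\Lambda$ the Green function. The path that attains $\BK(z)$ shows that the resistance from $z$ to $\Lambda^c$ is at most $|\Lambda|e^{-2\lambda(h(z)-\BK(z))}$. So $G_\Lambda(z,z)\leq C|\Lambda|e^{2\lambda\BK(z)}$. Summing over $U$ bounds the mean time in $U$ from every starting point, and the Markov property gives (a). For (b), use $G_\Lambda(z,x)=\pi(x)G_\Lambda(x,z)/\pi(z)\leq\pi(x)G_\Lambda(z,z)/\pi(z)$.
\end{proof}

We use a variant of Sznitman's regeneration times \cite{S}. Let $B$ be the set of edges from $-e_1$ to vertices of height $0$. Let $G$ be the event that $B$ is open, that $h(X_k)\geq0$ for all $k$, and that $h(X_k)\to\infty$. Under $\Pb_p$ the height attains its minimum, so by translation invariance the last two conditions hold with positive probability. Opening $B$ only alters the transition probabilities at finitely many sites, which are visited finitely often. Hence $\Pb(G)>0$, and we set $\Qb=\Pb(\cdot\,|\,G)\leq C\Pb_p$.

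Call $k\geq1$ a \emph{regeneration time} if $X_k=X_{k-1}+e_1$, if $h(X_i)<h(X_{k-1})$ for $i<k-1$, and if $G$ holds for the walk and environment seen from time $k$ and position $X_k$. Denote these times by $\tau_1<\tau_2<\cdots$. They cut the path into \emph{blocks}, the initial one being $[0,\tau_1]$, and their heights differ by at least $a$. Let $\tau(s)$ be the first regeneration time of height at least $s$, or $\infty$ if there is none. Let $\Hc_j$ be generated by the edges with an endpoint below height $j$, and $\Gc_j$ by $\Hc_j$ and the walk up to $\Delta_j$. Under $\Pb$, the edges in $\{h\geq j\}$ are independent of $\Gc_j$.

\begin{lem}\label{regen}
(a) Under $\Pb_p$, all the $\tau_i$ are finite, and the blocks after the initial one are i.i.d.\ copies of the initial block under $\Qb$. The path $X_{\tau(j+1)+\cdot}-X_{\tau(j+1)}$ has law $\Qb$, and is independent of $\Hc_j$ and the path up to $\tau(j+1)$.

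(b) $\Pb_p(\max_{k\leq\tau_1}|X_k|>r)\leq Ce^{-r^c}$ and $\Pb_p(\tau_1>t)\leq t^{-\gamma+o(1)}$.
\end{lem}

\begin{proof}
We begin with (b). Apply \eqref{exit} successively at scales $L,2L,4L,\dots$, with a union bound over the polynomially many starting points at each stage. This gives $\Pb_p(\inf_kh(X_k)\leq-L)\leq Ce^{-cL}$.

Let $j\in\{L,2L,\dots,L^2\}$. Given $\Gc_j$, and on $\{\Delta_j<\infty\}$, the time $\Delta_j+1$ is a regeneration time with $\Pb$-probability at least $c\Pb(G)$. Say that trial $j$ succeeds if no condition for this is violated by time $\Delta_{j+L}$, which is a $\Gc_{j+L}$-measurable event. All trials fail with probability at most $Ce^{-cL}$. A successful trial gives a regeneration unless the walk later descends by $L-2$ from $X_{\Delta_{j+L}}$. By \eqref{exit} and a union bound over that point, outside an event of probability $Ce^{-cL}$ the initial block lies in $\Bb(2L^2)$. This is the first bound.

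For the second, take $L=\lceil\log^2t\rceil$. By \eqref{bk}, $\BK\leq(1-\eps)(2\lambda)^{-1}\log t$ throughout $\Bb(2L^2)$, except with probability $t^{-(1-\eps)\gamma+o(1)}$. Now apply Lemma \ref{green}(a).

For (a), fix $k$ and $x$, and let $E_x$ be the set of edges with both endpoints below $h(x)$. The event $\{\tau_i=k,X_k=x\}$ is the intersection of the shifted event $G$ with a condition on $(X_0,\dots,X_k)$ and $E_x$. The quenched probability of such an initial path depends only on $E_x$ and $x+B$, and $x+B$ is open on the shifted event $G$. The quenched probability of a continuation in $G$ does not depend on $E_x$. So the continuation has law $\Qb$, independently of the initial path and $E_x$. Its regeneration times are the later regeneration times of $X$. The claims follow on summing over $i$, $k$ and $x$.
\end{proof}

\subsection{The tail of the regeneration time}\label{tailsec}

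\begin{thm}\label{tail}
Let $d\geq3$ and $\gamma>0$. Then $ct^{-\gamma}\leq\Qb(\tau_1>t)\leq Ct^{-\gamma}$ for $t\geq1$. If $\vec\ell$ is irrational, then $t^\gamma\Qb(\tau_1>t)$ converges to a constant $\Psi$. If $\vec\ell$ is rational, then there is a function $\Psi$, with $\Psi(e^{2\lambda\varrho}t)=\Psi(t)$ and $t^{-\gamma}\Psi(t)$ non-increasing, such that at its continuity points
\[\lim_{k\to\infty}(te^{2\lambda\varrho k})^\gamma\,\Qb(\tau_1>te^{2\lambda\varrho k})=\Psi(t).\]
\end{thm}

Suppose that a shape $T$ hangs. Let $\xi$ be the duration of an excursion from $-e_1$ into $T$ and back. Its mean is $m(T)=2+2e^{\lambda a}\sum_{\mathsf e\in E(T)}c(\mathsf e)$, so
\begin{equation}\label{mass}
m(\sigma\oplus T)=m(\sigma)+e^{2\lambda h_\sigma}m(T),\qquad ce^{2\lambda\hg T}\leq m(T)\leq C|T|e^{2\lambda\hg T}.
\end{equation}
By the commute time identity, the mean time to reach $-e_1$ from any vertex of $T$ is at most $|T|m(T)$. Hence
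\begin{equation}\label{mom}
E^\omega\xi^q\leq C_q(|T|m(T))^q,\qquad q\geq1.
\end{equation}
For $s\in\Rb$, define
\[\Phi(s)=\Qb(\tau_1>e^{2\lambda s}),\qquad M(s)=\sum_Tw(T)\ind\{m(T)>e^{2\lambda s}\}.\]

\begin{lem}\label{crude}
As $s\to\infty$, both $M(s)$ and $\Phi(s)$ equal $e^{-\zeta s+o(s)}$.
\end{lem}

\begin{proof}
For $M$, use \eqref{mass} and Proposition \ref{shapes}. The upper bound on $\Phi$ is Lemma \ref{regen}(b). For the lower bound we plant a trap, as in \cite{BC,FH}. Given $\Gc_j$, the shape $X_{\Delta_j}+e_1+T$ hangs with probability $(1-p)w(T)$. By \eqref{mom} and the Paley--Zygmund inequality, the walk then enters it and stays for time $m(T)/2$ with probability at least $c|T|^{-2}$. No regeneration occurs during this excursion. Sum over $T$ with $m(T)>2t$ and $\diam T\leq\log^2t$. For all large $j$, the block containing the step from time $\Delta_j$ thus lasts longer than $t$ with $\Pb_p$-probability at least $t^{-\gamma-o(1)}$. As $j\to\infty$, that probability is at most $o(1)+C\Qb[1+h(X_{\tau_1});\tau_1>t]$. H\"older's inequality completes the proof.
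\end{proof}

The main step is to show that, over a range of scales, $\Phi$ is a mixture of translates of $M$. We need no explicit information on the mixing measure.

\begin{lem}\label{factor}
There are $c,\rho>0$ such that, for every large $H$, some finite measure $\mu$ on $[0,H/5]$ satisfies, for all $s\in[(1-\rho)H,H]$,
\[\Phi(s+e^{-cH})-e^{-(\zeta+c)H}\leq\mu*M(s)\leq\Phi(s-e^{-cH})+e^{-(\zeta+c)H}.\]
\end{lem}

\begin{proof}
Choose $\eps>0$ small in terms of the model, then $\theta$ small in terms of $\eps$, and then $\rho$ small in terms of $\theta$. Set
\[r=\lfloor H/100\rfloor,\quad H'=\lfloor(1-\eps)H\rfloor,\quad n=\lceil e^{\theta H}\rceil,\quad t_0=e^{2\lambda H},\quad\Lambda^0=\Bb(2n).\]
Let $\Lambda$ be the set of vertices within distance $H^2$ of $\Lambda^0$, so that $|\Lambda|\leq e^{C\theta H}$. In this proof, tubes are counted only if they meet $\Lambda$. An event is \emph{minor} if it has probability at most $e^{-(\zeta+c)H}$ for some $c>0$.

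\emph{Step 1: a product formula.} Let $u$ be the least multiple of $r$ for which $S[u-r,u)$ has a tube. Take the lexicographically first vertex of $\Lambda$ in a tube of $S[u,u+r)$, and let $A$ be its cluster in $S[u,\infty)$. Suppose that these objects exist, and that $A$ is finite and has a neck in $\{h\geq u+10r\}$. Let $\{Y-e_1,Y\}$ be the lowest such neck, and $\Tc=Y+T$ the part of $A$ above it. This is a hanging shape. Let $N$ count the steps from $Y-e_1$ to $Y$ before the walk first visits a vertex outside $\Tc$ of height more than $h(Y)-a$. Define
\[\Ac(t)=\{Y\text{ is defined},\ \sqrt n\leq h(Y)\leq n,\ N\leq t_0^{1/5},\ Nm(T)>t\}.\]

Let $\omega^y$ be $\omega$ with all edges having an endpoint above $h(y)$ closed. The event $\{Y=y,\Tc=y+T\}$ is the intersection of two events. The first is that the construction applied to $\omega^y$ returns $y$. The second is that, among edges touching $y+T$ with an endpoint above $h(y)$, just those of $y+T$ are open. The second is independent of $\omega^y$, and has probability $c_0w(T)$ for a constant $c_0$. Removing the excursions into $\Tc$ shows that the quenched law of $N$ also depends only on $\omega^y$. Summing over $y$, $T$ and the value of $N$ gives
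\begin{equation}\label{prod}
\Pb(\Ac(e^{2\lambda s}))=\mu_0*M(s),\qquad s\in\Rb,
\end{equation}
for a finite measure $\mu_0$ on $[0,H/5]$. On $\Ac(t)$ the origin is joined to $Y$, so $\Ac(t)\setminus\Ic$ is negligible.

\emph{Step 2: the geometry near a deep trap.} By Proposition \ref{tubes}(a,b), outside a minor event, every finite cluster of a slab $S[l,\infty)$, $|l|\leq3n$, that meets $\Lambda$ has diameter at most $H^2$ and height at most $H+r$. Then $\BK\leq2H$ on $\Lambda^0$, and whenever $Y$ is defined,
\begin{equation}\label{size}
|T|\leq CH^{2d},\qquad\hg T\leq H-8r.
\end{equation}
For $z\in\Lambda^0$ put $J(z)=(h(z)-\BK(z),h(z)]$. If $l<l'$ are integers in $J(z)$, then $K_{S[l,\infty)}(z)$ is finite and contains a tube of $S[l,l')$.

Call $x\in\Lambda^0$ \emph{deep} if $\BK(x)>H'+1$. Suppose that there is such an $x$, and put $b=\lfloor h(x)\rfloor-H'$. Every slab inside $S[b,b+H')$ then has a tube. Outside a minor event, moreover:
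\begin{itemize}
\item[(i)] no slab of thickness $r$ disjoint from $S[b,b+H')$ has a tube;
\item[(ii)] every slab of thickness $r$ or $3r$ inside $S[b,b+H')$ has just one tube, and this has a neck in the middle third.
\end{itemize}
Indeed, fix $b$ and the offending slab, and apply Proposition \ref{tubes}(b,c) to that slab and to the remaining parts of $S[b,b+H')$, which are independent. A union bound gives a failure probability of at most $|\Lambda|^Ce^{-\zeta H'-\min\{\kappa,\zeta\}r+o(H)}$.

By (i) and (ii), $b<u<b+2r$, and $A$ is the finite cluster of $x$ in $S[u,\infty)$. Let $A'\subset A$ be the tube of $S[u+9r,u+12r)$. The cluster in this slab of any vertex of $A$ in the middle third contains a tube of the top or bottom third. So does $A'$, and by uniqueness the vertex is in $A'$. The neck given by (ii) is thus a neck of $A$. Hence $Y$ is defined, and $h(Y)<u+11r$.

Now let $z\in\Lambda^0$ have $\BK(z)>3r$. By (i), $J(z)\subset(b-r-2,b+H'+r+2)$, and so $\BK(z)\leq h(z)-u+3r+2$. If also $h(z)\geq u+3r$, take $l'=\min\{\lfloor h(z)\rfloor,b+H'\}$ and $l=l'-r\geq u$. Both $z$ and $x$ are joined in $S[l,\infty)$ to the unique tube of $S[l,l')$, so $z\in A$. We conclude that, for $z\in\Lambda^0\setminus\Tc$,
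\begin{equation}\label{other}
\BK(z)\leq15r,\qquad\text{and}\qquad\BK(z)\leq3r\ \text{ if }h(z)>h(Y)-a.
\end{equation}

\emph{Step 3: comparison with block durations.} Let $t=e^{2\lambda s}$ with $s\in[(1-\rho)H,H]$, and $t^\pm=t\pm2t_0e^{-\lambda r}$. We work under $\Pb_p$. Outside a negligible event, the walk leaves $\Lambda^0$ at the top, and all blocks starting below height $2n$ have diameter at most $\sqrt n/2$.

Given $\omega$, let $\xi_1,\xi_2,\dots$ be the durations of the excursions into $\Tc$, extended to an i.i.d.\ sequence. Put $m=m(T)$ and $j_0=\lceil4t_0/m\rceil$. On \eqref{size}, we have $\sqrt{j_0}\,|T|m\leq H^Ct_0e^{-8\lambda r}$. By \eqref{mom} and the Doob and Marcinkiewicz--Zygmund inequalities with $q$ arbitrarily large, outside a negligible event
\begin{equation}\label{lln}
\max_{j\leq j_0}|\xi_1+\dots+\xi_j-jm|\leq t_0e^{-\lambda r}.
\end{equation}
All these excursions start and end at $Y-e_1$, so they lie in one block. Up to a minor event, $\Ac(t)$ therefore implies that some non-initial block starting at height at most $n$ lasts longer than $t^-$.

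Conversely, suppose that a block starting at a height in $[2\sqrt n,n-\sqrt n]$ lasts longer than $t^+$. It ends before the walk leaves $\Lambda^0$. Since $\theta$ and $\rho$ are small in terms of $\eps$, Lemma \ref{green}(a) shows that, outside a negligible event, there is a deep vertex. So Step 2 applies. By \eqref{other} and the same lemma, the walk spends time at most $t_0^{1/5}$ in $\Lambda^0\setminus\Tc$ before leaving $\Lambda^0$. The block must then visit $\Tc$. It follows that $\sqrt n\leq h(Y)\leq n$ and $N\leq t_0^{1/5}$.

Let $z$ be the vertex at which the count $N$ stops. If $z\in\Lambda^0$, then $z\notin A$, $h(z)\geq u+10r$ and $\BK(z)\leq3r$. To return to $\Tc$, the walk must enter $A$ at a height less than $u+1$. By Lemma \ref{green}(b), it does so before leaving $\Lambda^0$ with quenched probability at most $C|\Lambda|^2e^{-14\lambda r}$. A deep vertex exists with probability at most $|\Lambda|e^{-\zeta H'+o(H)}$, so such a return is a minor event. Otherwise the block lasts at most $\xi_1+\dots+\xi_N+t_0^{1/5}$, and \eqref{lln} gives $Nm>t$. That is, $\Ac(t)$ occurs.

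\emph{Step 4: counting blocks.} Let $U\geq cn$ be the mean number of regenerations at heights at most $n$. At most $C\sqrt n$ of them lie outside $[2\sqrt n,n-\sqrt n]$. Write $q^\pm=\Qb(\tau_1>t^\pm)$. By Step 3, Lemma \ref{regen}(a) and the Bonferroni inequalities,
\[(U-C\sqrt n)q^+-C(nq^+)^2-e^{-(\zeta+c)H}\leq\Pb_p(\Ac(t))\leq Uq^-+e^{-(\zeta+c)H}.\]
Divide by $U$ and use Lemma \ref{crude} and \eqref{prod}. Since $\rho$ is small in terms of $\theta$, this gives the result with $\mu=\mu_0/(UP_p(\Ic))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
We first derive a renewal equation for $M$. Cutting at the lowest neck and using \eqref{mass} shows that $M\geq\nu*M$. Take $q>\gamma$ with $2\lambda q<\zeta+\kappa$ and $q<\gamma+1$. Then $2\lambda q\int_\Rb e^{2\lambda qs}(M-\nu*M)(s)\,ds$ equals
\[\sum_{T\text{ neckless}}w(T)m(T)^q+\sum_{\sigma,T}w(\sigma)w(T)\Big[\big(m(\sigma)+e^{2\lambda h_\sigma}m(T)\big)^q-\big(e^{2\lambda h_\sigma}m(T)\big)^q\Big],\]
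with $\sigma$ ranging over neckless links. The square bracket is at most $C|\sigma|^qe^{2\lambda qh_\sigma}m(T)^{(q-1)_+}$. By Proposition \ref{shapes}, both sums are finite.

Next we transfer this to $\Phi$. Take $\mu$ from Lemma \ref{factor} and put $D=\Phi-\mu*M$. Since $\Phi$ is monotone,
\[\int_{(1-\rho)H}^H|D|\leq He^{-(\zeta+c)H}+2e^{-cH}\Phi((1-\rho)H-1).\]
After decreasing $\rho$ and $c$, this is at most $e^{-(\zeta+c)H}$. Lemma \ref{factor} at $s=H$ and Lemma \ref{crude} give $\int e^{\zeta u}\mu(du)\leq e^{o(H)}$. Consequently, for each small $\eta>0$, $|D(s)|\leq e^{o(H)}e^{-(\zeta-\eta)s}$ on $\Rb$. Now
\[\Phi-\nu*\Phi=\mu*(M-\nu*M)+D-\nu*D.\]
On $[H-1,H]$, each term on the right has $L^1$ norm at most $e^{-(\zeta+c)H}$. For the first, this follows from the previous paragraph, as $\mu$ is supported in $[0,H/5]$. For the last, split $\nu$ at $\rho H-1$, and use $\int_{\rho H-1}^\infty e^{\zeta u}\nu(du)\leq Ce^{-\kappa\rho H/2}$.

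Put $f(s)=e^{\zeta s}\Phi(s)$, $\tilde\nu(du)=e^{\zeta u}\nu(du)$ and $g=f-\tilde\nu*f$. We have shown that $\int e^{c|s|}|g(s)|\,ds<\infty$. Since $\tilde\nu^{*k}*f(s)\leq e^{\zeta(s-ka)}$, iteration gives $f=\sum_{k\geq0}\tilde\nu^{*k}*g$. Furthermore,
\[\int_{-\infty}^sg=\int\tilde\nu(du)\int_{s-u}^sf\geq\int_{s-a}^sf=e^{o(s)}.\]
If $\int_\Rb g\leq0$, the left side would be at most $Ce^{-cs}$. So $\int_\Rb g>0$.

For continuous compactly supported $\phi$, the function $\phi*g$ is directly Riemann integrable, and the key renewal theorem \cite[Chapter XI]{Fe} applies to $\phi*f$. Let $\bar u$ be the mean of $\tilde\nu$. If $\vec\ell$ is irrational, then $\tilde\nu$ is non-arithmetic by Proposition \ref{shapes}, and $f(s+\cdot)$ converges vaguely to the constant $\bar u^{-1}\int g$ as $s\to\infty$. Otherwise $\tilde\nu$ has span $\varrho$, and $f(k\varrho+\cdot)$ converges vaguely to the periodic function $\varrho\bar u^{-1}\sum_jg(\cdot+j\varrho)$, which has positive mean. As $\Phi$ is monotone, the limit multiplied by $e^{-\zeta s}$ has a non-increasing version, and convergence holds at its continuity points. Monotonicity and periodicity keep the limit away from $0$ and $\infty$. All the claims follow on writing $t=e^{2\lambda s}$.
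\end{proof}

\subsection{Two walks in one environment}\label{two}

Let $\Pb^{(2)}$ and $\Pb_p^{(2)}$ be the annealed laws of two walks $X,X'$ that are independent given $\omega$. We now include both walks, stopped at $\Delta_j$ and $\Delta'_j$, in $\Gc_j$. The stopped walk $X'$ uses only $\Hc_j$ and independent randomness. So under $\Pb_p^{(2)}$, the blocks of $X$ after $\tau(j+1)$ are independent of $\Gc_j$. Write $\bar x=\Qb[X_{\tau_1}]$.

\begin{lem}\label{meet}
For $d\geq2$, uniformly in $R\geq1$,
\[\sum_{j=1}^n\Pb_p^{(2)}\big(|X_{\Delta_j}-X'_{\Delta'_j}|\leq R\big)\leq R^dn^{1-\beta+o(1)}.\]
\end{lem}

\begin{proof}
We first show that independent paths can avoid each other. Let $f:\Rb^d\to\Rb^{d-1}$ be linear with kernel $\Rb\bar x$. Under $\Qb$, $f(X_{\tau_1})$ is centred and has all moments. It is non-degenerate, since the walk can regenerate at $e_1$ and at each $2e_1+e_i$. By Donsker's theorem and Lemma \ref{regen}, we may normalise $f$ so that the points $(h(X_k)/m,f(X_k)/\sqrt m)$ converge in law, locally uniformly, to the graph of a standard Brownian motion in $\Rb^{d-1}$.

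Take independent paths of law $\Qb$, translated to start at points $z,z'$ with heights in $[4,4+a)$. Stop each at its first regeneration of height at least $m$. Let $\Dc_m$ be the event that the stopped paths are at distance more than $2$, that the part of each at heights at least $m-2$ has diameter at most $m^{1/4}$, and that their endpoints $y,y'$ satisfy $|f(y-y')|\geq\sqrt m$.

Given stopped paths in $\Dc_m$, the continuations are independent with law $\Qb$, and stay at heights at least $m$. So the conditional probability of $\Dc_{Km}$ is at least $\pi_K-o(1)$ as $m\to\infty$, where
\[\pi_K=\inf_{|x|\geq1}P\big(|x+W_t|>\tfrac12\text{ for all }t\leq K-1,\ |x+W_{K-1}|>\sqrt K\big)\]
and $W$ is the difference of two independent Brownian motions in $\Rb^{d-1}$. The usual hitting estimates give $\pi_K\geq cK^{-1/2}$ if $d=2$, and $\pi_K\geq c/\log K$ if $d\geq3$. Given $\eta>0$, choose $K$ with $\pi_K>K^{\beta-1-\eta}$, then $m_0$ large, and then $z,z'$ so far apart that $\Dc_{m_0}$ has positive probability. By induction on $i$, $\Dc_{K^im_0}$ has probability at least $cK^{i(\beta-1-\eta)}$. Thus the two paths, stopped on reaching height $n$, are at distance more than $2$ with probability at least $cn^{\beta-1-\eta}$.

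Now let $E_j$ be the event that $\Delta_j,\Delta'_j<\infty$ and $X_{\Delta_j}=X'_{\Delta'_j}$. Condition on $\Gc_j$ under $\Pb^{(2)}$, suppose that $E_j$ holds, and move the common point to the origin. The edges in $\{h\geq0\}$ are then unexplored. Fix lattice paths from $0$ to $z-e_1$ and $z'-e_1$ in $\{0\leq h<4\}$. Require that these paths, $z+B$ and $z'+B$ are open, that the walks follow the paths and step to $z$ and $z'$, and that they then trace a given pair of stopped paths at distance more than $2$. Whatever the other edges are, the forced steps have quenched probability at least $c$. The forced paths, the first continuation together with $z+B$, and the second together with $z'+B$ involve three disjoint sets of edges. So this event has probability at least $c\Pb(G)^2$ times the $\Qb\otimes\Qb$-probability of the pair.

Summing over pairs, with conditional probability at least $cn^{\beta-1-\eta}$, no $E_i$ with $j+6\leq i\leq j+n$ occurs. At most six indices $j\leq n$ can satisfy both $E_j$ and this property. Hence $\sum_{j\leq n}\Pb^{(2)}(E_j)\leq Cn^{1-\beta+\eta}$. Finally, with $q(x)=P_0^\omega(X_{\Delta_j}=x)$, we have $\sum_{|x-y|\leq R}q(x)q(y)\leq CR^d\sum_xq(x)^2$, which reduces the lemma to this bound.
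\end{proof}

\subsection{Proofs of the main theorems}\label{proofs}

From now on $\gamma\in(1,2)$. We prove the upper bounds of Theorem \ref{conc} first. Its last assertion is postponed, as it uses Theorem \ref{main}.

\begin{proof}[Proof of the upper bounds in Theorem \ref{conc}]
Let $R=\lceil(\log n)^{C_1}\rceil$. By Lemma \ref{regen}(b), we can take $C_1\geq2$ so large that, outside a negligible event, all blocks starting below height $2n$ have diameter at most $R$. Let $\Ic'\in\Hc_{3R}$ be the event that $0$ is joined to height $3R$. It contains $\Ic$ almost surely, and $\Ic'\setminus\Ic$ is negligible.

List the edges in $\{h\geq3R\}$ within distance $n$ of the origin as $\mathsf e_1,\mathsf e_2,\dots$, in order of the height of their lower endpoints. Let $\Kc_l$ be generated by $\Hc_{3R}$ and the first $l$ of them. For $n$-admissible $F$, write
\[V=\ind_{\Ic'}(E_0^\omega F-\Qb[F])=D_0+\sum_{l\geq1}D_l,\]
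where $D_0=\Eb[V|\Kc_0]$ and the $D_l$ are the martingale increments for $(\Kc_l)$.

Deleting $T$ consecutive steps from a path moves each of its points by at most $2T$. It thus changes $F$ by at most $\chi(T)=2\min\{1,Tn^{-1/\gamma}\}$. The function $\chi$ is subadditive, and since $\gamma<2$, Lemma \ref{regen}(b) gives
\begin{equation}\label{chi}
\Eb_p[\chi(\tau_1)^2]+\Qb[\chi(\tau_1)^2]\leq n^{-1+o(1)}.
\end{equation}
Deleting the steps before $\tau(3R+1)$ leaves a path of law $\Qb$ that is independent of $\Kc_0$. Therefore
\[|D_0|\leq\delta_0:=\ind_{\Ic'}\Eb[\chi(\tau(3R+1))\,|\,\Kc_0].\]
At most $CR$ blocks are deleted, so $\Eb\delta_0^2\leq n^{-1+o(1)}$.

Next let the lower endpoint of $\mathsf e_l$ have height in $[j,j+1)$. Let $\sigma$ be the first time the walk visits an endpoint of $\mathsf e_l$, and $N_l=\{\sigma<\infty\}$. On $N_l$, let $\bar F$ be the mean of $F$ for the path obtained by following $X$ up to $\sigma$ and then an independent path of law $\Qb$. Off $N_l$, put $\bar F=F$. The law of the walk stopped at $\sigma$ does not depend on the state of $\mathsf e_l$, and so neither does $E_0^\omega\bar F$.

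On $N_l\cap\Ic$ we have $\Delta_j\leq\sigma<\tau(j+2)$. Delete the steps between $\sigma$ and $\tau(j+2)$, and apply Lemma \ref{regen}(a), noting that $\Kc_l\subset\Hc_{j+1}$. With $\chi_j=\chi(\tau(j+2)-\Delta_j)$, interpreted as $2$ off $\Ic$, we get
\[|\Eb[F-\bar F\,|\,\Kc_l]|\leq\Eb[\chi_j\ind_{N_l}\,|\,\Kc_l].\]
Each state of $\mathsf e_l$ has probability at least $\min\{p,1-p\}$, so
\[|D_l|\leq\delta_l:=C\ind_{\Ic'}\Eb[\chi_j\ind_{N_l}\,|\,\Kc_{l-1}].\]
These bounds are predictable and do not depend on $F$.

Let $N'_l$ be the event $N_l$ for $X'$. By the Jensen and Cauchy--Schwarz inequalities,
\[\Eb\delta_l^2\leq C\Eb^{(2)}[\chi_j^2\ind_{N_l\cap N'_l};\Ic'].\]
Put $i=j-2R$, and suppose that $\Ic$ holds and the blocks of both walks have diameter at most $R$. The vertices with height in $[j,j+2)$ that $X$ visits are then within $CR^2$ of $X_{\Delta_i}$, and likewise for $X'$. Also, $\tau(j+2)-\Delta_j$ is at most the total duration of the $CR$ blocks that follow $\tau(i+1)$, and these are independent of $\Gc_i$. By \eqref{chi}, the sum of $\Eb\delta_l^2$ over the edges belonging to a given $j$ is thus, up to a negligible term, at most
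\[n^{-1+o(1)}\,\Pb_p^{(2)}\big(|X_{\Delta_i}-X'_{\Delta'_i}|\leq CR^2\big).\]
Lemma \ref{meet} now gives
\begin{equation}\label{sum}
\Eb V^2\leq\sum_{l\geq0}\Eb\delta_l^2\leq n^{-\beta+o(1)}.
\end{equation}
This proves the variance bound, and shows that $|\Eb_pF-\Qb[F]|\leq n^{-\beta/2+o(1)}$ uniformly in $F$.

Fix $\eta>0$. By \eqref{sum} and the Borel--Cantelli lemma, almost surely $\sum_{l\geq0}\delta_l^2\leq n^{-\beta+\eta}$ for all large $n$ that are powers of $2$. Since the $\delta_l$ are predictable, the Azuma--Hoeffding argument gives, for each admissible $F$,
\[P_p\Big(\Big|\sum_{l\geq1}D_l\Big|>n^{-\beta/2+\eta},\ \sum_l\delta_l^2\leq n^{-\beta+\eta}\Big)\leq2e^{-n^\eta/2}.\]
Apply this to the functions $F_k/2$, $n/2\leq k\leq n$, all of which are $n$-admissible. A union bound and the Borel--Cantelli lemma give the almost-sure estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
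Let $t_k=\tau_{k+1}-\tau_k$, $\bar t=\Qb[\tau_1]$ and $\Sigma_k=\sum_{i\leq k}(t_i-\bar t)$. Define $\Sc$ by taking $\psi=\Psi/\bar t$. Theorem \ref{tail} gives vague convergence of $n\Qb(\tau_1/n^{1/\gamma}\in\cdot)$ on $(0,\infty)$, along the sequences in the statement. Its upper bound also gives
\[n^{1-2/\gamma}\Qb[\tau_1^2;\tau_1\leq xn^{1/\gamma}]\leq Cx^{2-\gamma},\qquad n^{1-1/\gamma}\Qb[\tau_1;\tau_1>xn^{1/\gamma}]\leq Cx^{1-\gamma}.\]
By the functional limit theorem for i.i.d.\ arrays \cite[Chapters 15 and 16]{Ka}, $n^{-1/\gamma}\Sigma_{\lfloor nt/\bar t\rfloor}$ converges under $\Pb_p$ to $\Sc_t$ in case (a), and to $b^{-1/\gamma}\Sc_{bt}$ in case (b).

Fix $\eta\in(1/2,1/\gamma)$. By Lemma \ref{regen}, almost surely $X_i=k\bar x+O(k^\eta)$ for $\tau_k\leq i\leq\tau_{k+1}$. Thus $\vec v=\bar x/\bar t$. For such $i$, and for $h(X_{\tau_k})\leq s\leq h(X_{\tau_{k+1}})$,
\begin{equation}\label{blocks}
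X_i-i\vec v=-(i-k\bar t)\vec v+O(k^\eta),\qquad\Delta_s-s/v=(\Delta_s-k\bar t)+O(k^\eta).
\end{equation}
In the course of the block, both bracketed terms increase from $\Sigma_{k-1}+O(1)$ to $\Sigma_k+O(1)$. Also $i/k\to\bar t$ and $s/k\to v\bar t$. Parametrise the completed graphs block by block. Almost surely, the two processes in \eqref{lim} then have parametrisations whose distance from those of
\[-n^{-1/\gamma}\Sigma_{\lfloor nt/\bar t\rfloor}\vec v\qquad\text{and}\qquad n^{-1/\gamma}\Sigma_{\lfloor nt/(v\bar t)\rfloor}\]
tends to zero locally uniformly. So $M_1$ convergence of one of these processes implies that of the others (see \cite[Chapter 12]{W}), both under $\Pb_p$ and under $P_0^\omega$ for almost every $\omega$. In particular, \eqref{lim} holds under $\Pb_p$.

For an integer $K$, the $M_1$ metric on $D([0,K],\Rb^d)$ is separable and dominated by the uniform metric. Choose a countable convergence-determining family of bounded Lipschitz functions for it. Composed with the first process in \eqref{lim}, each is a constant multiple of a $Kn$-admissible function. By Theorem \ref{conc}, for almost every $\omega$ its quenched and annealed means differ by $o(1)$ along all $n$. This gives the first limit in \eqref{lim} under $P_0^\omega$, and hence the second.
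\end{proof}

\begin{proof}[Proof of the last assertion of Theorem \ref{conc}]
By the annealed form of Theorem \ref{main}, $n^{-1/\gamma}\max_{k\leq n}|h(X_k)-kv|$ is tight, and every subsequential limit of $n^{-1/\gamma}(h(X_n)-nv)$ is centred. So $\limsup_n\Eb_pF_n<1$.

For small $\eps>0$, let $H=\lceil(1+\eps)\zeta^{-1}\log n\rceil$. Let $E$ be the event that $K_{S[-H,\infty)}(0)$ has diameter at most $H^2$. By \eqref{bk} and Proposition \ref{tubes}(a), $\Pp(E)\geq n^{-1-\eps-o(1)}$. On $E$, reversibility gives $P_0^\omega(X_i=z)\leq Ce^{-2\lambda H}$ for every $i$ and every $z$ in the lowest layer of this cluster. With probability tending to one, the walk therefore stays in the cluster until time $n^{(1+\eps/2)/\gamma}$, and $\tau(H^2+2)$ comes later. Outside a negligible event, this regeneration has height $n^{o(1)}$. The path after it has law $\Qb$, independently of $E$ and the past. By the tightness above, $\Eb_p[F_n|E]\to1$. The variance is at least $\Pp(E)(\Eb_p[F_n|E]-\Eb_pF_n)^2\geq n^{-1-\eps-o(1)}$.
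\end{proof}

\begin{proof}[Proof of Theorem \ref{as}]
Given Theorem \ref{tail} and \eqref{blocks}, these are classical arguments for i.i.d.\ sums (cf.\ \cite{Fe2,M}).

(a) Let $a_k=(k\varphi(k))^{1/\gamma}$. If $\sum a_k^{-\gamma}<\infty$, then $\sum(t_k-\bar t)/a_k$ converges by the three-series theorem. Kronecker's lemma gives $\Sigma_k=o(a_k)$, and \eqref{blocks} shows that the upper limit is $0$. If the series diverges, then so does $\sum_ka_{Kk}^{-\gamma}$ for every integer $K>\bar t$. By the second Borel--Cantelli lemma, $t_k>Ka_{Kk}\geq Ka_{\tau_{k+1}}$ infinitely often. At one end $i$ of such a block, $|h(X_i)-iv|\geq vKa_i/3$. As $K$ is arbitrary, the upper limit is infinite.

(b) By Theorem \ref{tail}, $\log\Eb_pe^{-\theta(t_1-\bar t)}\sim\Psi\Gamma(2-\gamma)\theta^\gamma/(\gamma-1)$ as $\theta\downarrow0$. Put
\[a_k=k^{1/\gamma}(\log\log k)^{1-1/\gamma},\qquad x_0=\tfrac\gamma{\gamma-1}(\Psi\Gamma(2-\gamma))^{1/\gamma}.\]
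Exponential tilting, as in the G\"artner--Ellis theorem, gives for $x>0$
\[\Pb_p(-\Sigma_k>xa_k)=(\log k)^{-(x/x_0)^{\gamma/(\gamma-1)}+o(1)}.\]
By Doob's inequality, the upper bound also holds for $\max_{i\leq k}(-\Sigma_i)$. The Borel--Cantelli lemma along geometric sequences of ratio close to one yields $\limsup(-\Sigma_k)/a_k\leq x_0$.

For the reverse inequality, take $k_j=\lceil\exp(j^{1+\eps})\rceil$ with $\eps$ small, and apply the second Borel--Cantelli lemma to the independent increments $\Sigma_{k_j}-\Sigma_{k_{j-1}}$. The proof of (a) with $\varphi(k)=1+\log^2k$ shows that $\Sigma_{k_{j-1}}=o(a_{k_j})$. So $\limsup(-\Sigma_k)/a_k=x_0$. By \eqref{blocks}, the upper limit in the theorem is $vx_0\bar t^{-1/\gamma}$, which is the stated constant.
\end{proof}

\end{document}
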